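# Hyperbolic geodesics and the Shapiro–Sundberg problems for composition operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the remaining half of the Shapiro–Sundberg conjecture: two composition operators on $H^2$ with compact difference are joined by a norm-continuous path of composition operators. We determine the connected component of the compact composition operators, and we show that the non-isolated operators are exactly the limits of those with non-extreme symbols. We also classify all components on the weighted Bergman spaces, and characterize compactness of arbitrary finite linear combinations on $H^2$. The main tool is a family of analytic self-maps whose boundary values move along hyperbolic geodesics.

## 1. Introduction

Let $\mathbb D$ be the unit disc and $\mathbb T$ its boundary, with normalized area measure $A$ and arc length measure $m$. A *symbol* is an analytic map $\varphi:\mathbb D\to\mathbb D$, and $C_\varphi f=f\circ\varphi$. We write $\mathcal C(X)$ for the set of composition operators on a space $X$, with the norm topology, and $\|\cdot\|_e$ for the essential norm. A symbol is *extreme* if it is an extreme point of the unit ball of $H^\infty$, that is, if $\int\log(1-|\varphi|^2)\,dm=-\infty$. Put
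$$
k_a(x)=\frac{\sqrt{1-|a|^2}}{1-\bar a x},\qquad
\rho(x,y)=\left|\frac{x-y}{1-\bar xy}\right|,\qquad
w_\varphi(z)=\frac{1-|z|^2}{1-|\varphi(z)|^2}.
$$

### Previous results

Berkson [2] showed that $C_\varphi$ is isolated in $\mathcal C(H^2)$ when $|\varphi|=1$ on a set of positive measure. Shapiro and Sundberg [14] proved that isolated operators have extreme symbols. They showed that the converse fails in general but holds for sufficiently regular univalent maps. They asked for descriptions of the components, the isolated points and the compact differences, and conjectured:

> $C_\varphi$ and $C_\psi$ lie in the same component of $\mathcal C(H^2)$ if and only if $C_\varphi-C_\psi$ is compact.

Moorhouse and Toews [12] and Bourdon [3] disproved "only if". Gallardo-Gutiérrez, González, Nieminen and Saksman [9] then found non-compact operators in the component of the compact ones, leaving open the description of that component.

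Kriete and Moorhouse [10] proved "if" for a class of symbols with finitely many contact points of finite order. For a related class they determined the compact linear combinations. Compact differences for arbitrary symbols were characterized by Choe, Choi, Koo and Yang [4] and by Choe, Choi, Koo and Park [5]. To my knowledge, the "if" half of the conjecture has remained open; it is singled out in [15].

### New results

**Theorem A.** *If $C_\varphi-C_\psi$ is compact on $H^2$, then $C_\varphi$ and $C_\psi$ are joined by a norm-continuous path of composition operators. In fact, for every $\varphi$, the set $\{C_\psi: C_\varphi-C_\psi\text{ is compact}\}$ is contractible.*

**Theorem B.** *The following are equivalent.*

1. *$C_\varphi$ lies in the component of $\mathcal C(H^2)$ containing the compact composition operators.*
2. *$C_\varphi$ is joined to a compact operator by a path in $\mathcal C(H^2)$.*
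3. *$\varphi$ has no finite angular derivative, and $C_\varphi$ is not isolated.*
4. *$C_\varphi$ is a norm limit of operators whose symbols are non-extreme and have no finite angular derivative.*

In particular, for a non-extreme symbol, the absence of finite angular derivatives is necessary and sufficient.

Put $\tau_\varphi(a)=\|C_\varphi k_a\|^2$ and $d\lambda=dA/(1-|a|^2)$.

**Theorem C.** *The following are equivalent.*

1. *$C_\varphi$ is not isolated in $\mathcal C(H^2)$.*
2. *$\inf_{\psi\ne\varphi}\|C_\varphi-C_\psi\|_e=0$.*
3. *$C_\varphi$ is a norm limit of operators with non-extreme symbols.*

*Moreover, if $\delta>0$ and $\lambda\{\tau_\varphi>\delta\}=\infty$, then $\|C_\varphi-C_\psi\|_e^2\ge\delta$ for every $\psi\neq\varphi$.*

On the Bergman spaces $A^2_\alpha$, $\alpha>-1$, the component problem has a complete and explicit answer.

**Theorem D.** *The following are equivalent.*

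1. *$C_\varphi$ and $C_\psi$ lie in the same component of $\mathcal C(A^2_\alpha)$.*
2. *The map $t\mapsto C_{(1-t)\varphi+t\psi}$ is continuous from $[0,1]$ to $\mathcal C(A^2_\alpha)$.*
3. *For every sequence $(z_k)$ in $\mathbb D$,*
$$
\rho(\varphi(z_k),\psi(z_k))\to1\quad\Longrightarrow\quad w_\varphi(z_k)+w_\psi(z_k)\to0. \tag{1.1}
$$

*Condition (1.1) is also necessary for $C_\varphi$ and $C_\psi$ to lie in the same component of $\mathcal C(H^2)$.*

Continuity of the straight segment on Bergman spaces was characterized by Abanin, Khoi and Tien [1]. The new point is that mere connectedness forces (1.1). Corollary 6.1 deduces explicit answers to the component and isolation problems on $H^2$ for all symbols with bounded derivative.

Finally, we answer the main question of [10] on $H^2$ for arbitrary symbols.

**Theorem E.** *For $T=\sum_{j=1}^nc_jC_{\varphi_j}$ acting on $H^2$,*
$$
\|T\|_e^2\asymp\limsup_{|a|\to1}\,(1-|a|^2)\int_{\mathbb T}\Big|\sum_{j=1}^n\frac{c_j}{1-\bar a\varphi_j}\Big|^2dm,
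$$
*with constants depending only on $n$.*

For differences, this kernel test is due to [5]. Linear combinations on Bergman spaces were treated in [6].

We do not classify all components of $\mathcal C(H^2)$: the general case of symbols with finite angular derivatives remains open.

### Facts used

Besides standard function theory, for which see [7], we use the following two results.

**Julia–Carathéodory theorem.** Let $\zeta,\eta\in\mathbb T$. A symbol $\varphi$ has a finite angular derivative at $\zeta$, with $\varphi(\zeta)=\eta$ and $|\varphi'(\zeta)|\le M$, if and only if
$$
\frac{|\eta-\varphi(z)|^2}{1-|\varphi(z)|^2}\le M\,\frac{|\zeta-z|^2}{1-|z|^2}\qquad(z\in\mathbb D). \tag{1.2}
$$

**MacCluer's theorem** [11]. If $C_\varphi$ and $C_\psi$ lie in the same component of $\mathcal C(H^2)$ and $\varphi$ has a finite angular derivative at $\zeta$, then so does $\psi$, with $\psi(\zeta)=\varphi(\zeta)$ and $\psi'(\zeta)=\varphi'(\zeta)$.

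## 2. The kernel test

**Lemma 2.1.** *For each $n$ there is a constant $C_n$ with the following property. Let $x_1,\dots,x_n\in\mathbb D$ and $u_1,\dots,u_n\in\mathbb C$, and put $R(a)=\sum_j\bar u_j(1-\bar x_ja)^{-2}$. Then every analytic $F$ on $\mathbb D$ satisfies*
$$
\Big|\sum_ju_jF(x_j)\Big|^2\le C_nI,\qquad I=\int_{\mathbb D}|FR|^2(1-|a|^2)^2\,dA .
$$

*Proof.* Let $\sigma$ be an automorphism of $\mathbb D$. Replace $F$ by $(F\circ\sigma)\sigma'$, $x_j$ by $\tilde x_j=\sigma^{-1}(x_j)$, and $u_j$ by $u_j/\sigma'(\tilde x_j)$. By the transformation law of the Bergman kernel, $R$ becomes $(R\circ\sigma)\sigma'$. Hence $I$ and each term $u_jF(x_j)$ are unchanged.

Suppose the lemma fails, and take a sequence of data, indexed by $k$, with $|\sum_j u_jF(x_j)|^2>kI$. Pass to a subsequence along which the hyperbolic distance between each pair $x_i,x_j$ either stays bounded or tends to infinity. Bounded distance partitions the indices into clusters. Along a further subsequence, one cluster $J$ satisfies
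$$
\Big|\sum_{j\in J}u_jF(x_j)\Big|^2>kI/n^2. \tag{2.1}
$$
By invariance, we may assume that $|x_j|\le r<1$ for $j\in J$ and $|x_j|\to1$ for $j\notin J$.

Fix $s\in(r,1)$, and let $f'=F$ with $f(0)=0$. For large $k$, the residue theorem gives
$$
\sum_{j\in J}u_jF(x_j)=\frac1{2\pi i}\oint_{|z|=s}f(z)\,\overline{R(1/\bar z)}\,\frac{dz}{z^2}. \tag{2.2}
$$
In particular $R\not\equiv0$. Write $R=P/Q$, where $Q(a)=\prod_j(1-\bar x_ja)^2$ and $\deg P\le2n-2$. After rescaling the $u_j$ and passing to a subsequence, $P$ converges to a polynomial $P_\infty\neq0$.

For large $k$, $|Q|$ is uniformly bounded below on $|a|=1/s$. So the modulus of (2.2) is at most $C\max_{|z|\le s}|F|$.

Choose a closed annulus $Y$ centred at $0$, contained in $\{s<|a|<1\}$ and free of zeros of $P_\infty$. Since $|Q|\le4^n$ on $\mathbb D$, we have $|R|\ge c>0$ on $Y$ for large $k$. By Cauchy's formula,
$$
\max_{|z|\le s}|F|^2\le C\int_Y|F|^2dA\le C'I .
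$$
The constants do not depend on $k$, which contradicts (2.1). ∎

Put $e_a(x)=xk_a(x)$. These unit vectors tend weakly to zero as $|a|\to1$, and
$$
e_a'(x)=\frac{\sqrt{1-|a|^2}}{(1-\bar ax)^{2}},\qquad k_a=\sqrt{1-|a|^2}+\bar ae_a .
$$

**Proof of Theorem E.** The right side in the theorem is $\limsup\|Tk_a\|^2=\limsup\|Te_a\|^2$, which is at most $\|T\|_e^2$.

For the converse, apply Lemma 2.1 with $x_j=\varphi_j(z)$, $u_j=c_j\varphi_j'(z)$ and $F=f'$. This gives
$$
|(Tf)'(z)|^2\le C_n\int_{\mathbb D}|f'(a)|^2\,|(Te_a)'(z)|^2\,(1-|a|^2)\,dA(a).
$$
Integrate against $(1-|z|^2)\,dA(z)$, and use
$$
\tfrac12\|g-g(0)\|^2\le\int_{\mathbb D}|g'|^2(1-|z|^2)\,dA\le\|g\|^2 .
$$
The result is
$$
\|Tf-(Tf)(0)\|^2\le2C_n\int_{\mathbb D}|f'(a)|^2\,\|Te_a\|^2\,(1-|a|^2)\,dA(a). \tag{2.3}
$$
If $(f_k)$ is a weakly null sequence of unit vectors, then $(Tf_k)(0)\to0$ and $f_k'\to0$ locally uniformly. Hence
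$$
\limsup_k\|Tf_k\|^2\le2C_n\limsup_{|a|\to1}\|Te_a\|^2 .
$$
The supremum of the left side over all such sequences is $\|T\|_e^2$. ∎

For two symbols, define on $\mathbb T$
$$
\Delta_a(\varphi,\psi)=|e_a\circ\varphi-e_a\circ\psi|
=\frac{\sqrt{1-|a|^2}\,|\varphi-\psi|}{|1-\bar a\varphi|\,|1-\bar a\psi|}.
$$
Set $d(\varphi,\psi)=\sup_a\|\Delta_a(\varphi,\psi)\|_2$ and $d_e(\varphi,\psi)=\limsup_{|a|\to1}\|\Delta_a(\varphi,\psi)\|_2$. Note that $\Delta_0=|\varphi-\psi|$ and
$$
\Delta_a(\varphi,\psi)\le(1-r)^{-2}|\varphi-\psi|\qquad(|a|\le r). \tag{2.4}
$$

**Corollary 2.2.** *With absolute constants, $\|C_\varphi-C_\psi\|\asymp d(\varphi,\psi)$ and $\|C_\varphi-C_\psi\|_e\asymp d_e(\varphi,\psi)$.*

*Proof.* Let $T=C_\varphi-C_\psi$, $x=\varphi(0)$ and $y=\psi(0)$. In view of Theorem E and (2.3), it remains to bound $|(Tf)(0)|$ for $\|f\|\le1$. Computing the distance between the Szegő kernels at $x$ and $y$ gives
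$$
|f(x)-f(y)|^2\le\rho(x,y)^2\Big(\frac1{1-|x|^2}+\frac1{1-|y|^2}-1\Big).
$$
This is at most $|(Te_x)(0)|^2+|(Te_y)(0)|^2\le2d(\varphi,\psi)^2$. ∎

We may therefore identify $\mathcal C(H^2)$ with the set of symbols under the metric $d$.

## 3. Geodesic interpolation

The usual path between two symbols is the straight segment. It is hard to control on $H^2$, because $|k_a|$ can be much larger on a chord than at either endpoint. We replace chords by hyperbolic geodesics. This is compatible with analyticity if we prescribe only the geodesic, and let a conjugate function choose the position on it.

Fix symbols $\varphi\ne\psi$. Their boundary values differ almost everywhere, so $\operatorname{Re}(1-\bar\varphi\psi)>0$ a.e. Define
$$
\xi=-\arg(1-\bar\varphi\psi)\in(-\tfrac\pi2,\tfrac\pi2),\qquad
p(z)=\exp\Big(i\int_{\mathbb T}\frac{\zeta+z}{\zeta-z}\,\xi(\zeta)\,dm(\zeta)\Big).
$$
Then $\log p\in H^2$, $\operatorname{Re}p>0$ in $\mathbb D$, and
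$$
p\,(1-\bar\varphi\psi)>0\quad\text{a.e. on }\mathbb T. \tag{3.1}
$$
Interchanging $\varphi$ and $\psi$ replaces $p$ by $1/p$.

For $a\in\mathbb D$ put
$$
p_a=p\,\frac{1-\bar a\psi}{1-\bar a\varphi},\qquad \sigma_a(x)=\frac{x-a}{1-\bar ax}.
$$
Wherever (3.1) holds,
$$
p_a\big(1-\overline{\sigma_a(\varphi)}\,\sigma_a(\psi)\big)=\frac{(1-|a|^2)\,p\,(1-\bar\varphi\psi)}{|1-\bar a\varphi|^2}>0 .
$$
The factor in parentheses on the left has nonnegative real part. Hence, outside a single null set of $\mathbb T$,
$$
\operatorname{Re}p_a\ge0\qquad\text{for all }a\in\mathbb D. \tag{3.2}
$$

If $\omega\in H^\infty$ and $|1+\omega p|$ is bounded away from zero in $\mathbb D$, define
$$
\chi_\omega=\frac{\varphi+\omega p\,\psi}{1+\omega p}=\psi+\frac{\varphi-\psi}{1+\omega p}\in H^\infty .
$$
Direct calculation gives
$$
1-\bar a\chi_\omega=(1-\bar a\varphi)\,\frac{1+\omega p_a}{1+\omega p}, \tag{3.3}
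$$
and, where $1+\omega p_a\neq0$,
$$
e_a(\chi_\omega)=e_a(\psi)+\frac{e_a(\varphi)-e_a(\psi)}{1+\omega p_a}. \tag{3.4}
$$
For now we take $\omega$ to be a constant $t\ge0$. Thus $\chi_0=\varphi$, and we set $\chi_\infty=\psi$. Geometrically, for almost every $\zeta$, the point $\chi_t(\zeta)$ traces the geodesic from $\varphi(\zeta)$ to $\psi(\zeta)$. The proofs use only the formulas above.

**Proposition 3.1.**

*(a) For $0<t<\infty$, $\chi_t$ is a non-extreme symbol.*

*(b) For $0\le s<t\le\infty$ and $a\in\mathbb D$,*
$$
\Delta_a(\chi_s,\chi_t)\le(1-s/t)\,\Delta_a(\varphi,\psi)\quad\text{a.e.}
$$

*(c) $\limsup_{t\to0}d(\varphi,\chi_t)\le d_e(\varphi,\psi)$.*

*(d) If $\varphi$ has no finite angular derivative, then neither has $\chi_t$ for $0<t<\infty$.*

*Proof.* (a) By (3.1), almost everywhere on $\mathbb T$,
$$
|1+tp|^2(1-|\chi_t|^2)=1-|\varphi|^2+2t|p|\,|1-\bar\varphi\psi|+t^2|p|^2(1-|\psi|^2).
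$$
Since $|1-\bar\varphi\psi|\ge|\varphi-\psi|$, it follows that
$$
1-|\chi_t|^2\ge\left|\frac{2tp\,(\varphi-\psi)}{(1+tp)^2}\right| .
$$
The right side is the modulus of a nonzero bounded analytic function, so its logarithm is integrable. Hence $\chi_t$ maps $\mathbb D$ into $\mathbb D$ and is non-extreme.

(b) By (3.2), $|1+tp_a|\ge\max(1,t|p_a|)$. For finite $t$ this gives
$$
\Big|\frac1{1+sp_a}-\frac1{1+tp_a}\Big|=\frac{(t-s)|p_a|}{|1+sp_a|\,|1+tp_a|}\le\frac{t-s}t .
$$
Now apply (3.4). For $t=\infty$, use $|1+sp_a|\ge1$.

(c) As $t\to0$, $\chi_t\to\varphi$ in $L^2$ by bounded convergence. Use (2.4) for $|a|\le r$ and (b) for $|a|>r$, and then let $r\to1$.

(d) By (b), $t\mapsto\chi_t$ is $d$-continuous on $(0,\infty)$. Suppose one of these maps has a finite angular derivative at $\zeta$. By MacCluer's theorem, they all satisfy (1.2) with the same $\eta$ and $M$. Letting $t\to0$ with $z$ fixed shows that $\varphi$ satisfies (1.2), a contradiction. ∎

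**Proof of Theorem A.** Let $\mathcal X=\{\psi:d_e(\varphi,\psi)=0\}$. For $\psi\in\mathcal X\setminus\{\varphi\}$ and $t\in[0,\infty]$ put $H(\psi,t)=\chi_t$, and put $H(\varphi,t)=\varphi$. Then $H(\psi,0)=\varphi$ and $H(\psi,\infty)=\psi$. By Proposition 3.1(b),
$$
\Delta_a(\varphi,H(\psi,t))\le\Delta_a(\varphi,\psi), \tag{3.5}
$$
so $H$ takes values in $\mathcal X$. It remains to prove that $H$ is continuous.

Let $(\psi_k,t_k)\to(\psi,t)$. If $\psi=\varphi$, then (3.5) gives the required convergence.

Otherwise, since $\psi_k\to\psi$ in $L^2$, the corresponding bounded functions $\xi$ converge in measure, and hence in $L^2$. The corresponding functions $\log p$ then converge in $H^2$. Therefore $H(\psi_k,t_k)\to H(\psi,t)$ in measure, and hence in $L^2$. Apply (2.4) for $|a|\le r$, and (3.5) with the triangle inequality for $|a|>r$. This gives
$$
\limsup_k d\big(H(\psi_k,t_k),H(\psi,t)\big)\le2\sup_{|a|>r}\|\Delta_a(\varphi,\psi)\|_2 .
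$$
The right side tends to zero as $r\to1$. ∎

## 4. Isolated points

**Proof of Theorem C.** Clearly 1 implies 2. By Proposition 3.1(a) and (c), 2 implies 3. Assume 3. If $\varphi$ is extreme, the approximating symbols differ from $\varphi$, so $C_\varphi$ is not isolated. If $\varphi$ is non-extreme, then $C_\varphi$ is not isolated by the theorem of Shapiro and Sundberg quoted in the introduction.

For the last assertion, let $\psi\neq\varphi$. For distinct $x,y\in\overline{\mathbb D}$,
$$
\int_{\mathbb D}\frac{dA(a)}{|1-\bar ax|\,|1-\bar ay|}\le\int_{\mathbb D}\frac{dA(a)}{|a-x|\,|a-y|}\le C\log\frac4{|x-y|}.
$$
Since $\varphi-\psi$ is a nonzero bounded analytic function, Fubini's theorem gives
$$
\int_{\mathbb D}|\langle C_\varphi k_a,C_\psi k_a\rangle|\,d\lambda(a)\le C\int_{\mathbb T}\log\frac4{|\varphi-\psi|}\,dm<\infty .
$$
The measure $\lambda$ is finite on compact sets. So if $\lambda\{\tau_\varphi>\delta\}=\infty$, this set contains a sequence $a_j$ with $|a_j|\to1$ along which the inner products tend to zero. Then
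$$
\|C_\varphi-C_\psi\|_e^2\ge\limsup_j\|(C_\varphi-C_\psi)k_{a_j}\|^2\ge\delta.\qquad∎
$$

Fubini's theorem also gives
$$
\int_{\mathbb D}\tau_\varphi\,d\lambda=\int_{\mathbb T}|\varphi|^{-2}\log\frac1{1-|\varphi|^2}\,dm .
$$
Thus $\varphi$ is non-extreme exactly when $\tau_\varphi\in L^1(\lambda)$, and for every symbol
$$
\tau_\varphi\in L^1(\lambda)\ \Longrightarrow\ C_\varphi\text{ is not isolated}\ \Longrightarrow\ \lambda\{\tau_\varphi>\delta\}<\infty\text{ for all }\delta>0 .
$$

## 5. The component of the compact operators

For a non-compact difference, the path $\chi_t$ may be discontinuous at its endpoints. We replace the constant $t$ by analytic functions $\omega_s$ that switch on one arc at a time. The idea of sweeping around the circle, and the compactness argument in the next lemma, come from [9].

**Lemma 5.1.** *If $\varphi$ has no finite angular derivative, then $\sup_a\int_J|e_a\circ\varphi|^2dm\to0$ as $m(J)\to0$, uniformly over arcs $J$.*

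*Proof.* Otherwise there are arcs $J_k$ shrinking to a point $\zeta$, and points $a_k\to\eta$, for which the integrals are at least $c>0$. Necessarily $|\eta|=1$. The function
$$
u_k=\frac{1-|a_k\varphi|^2}{|1-\bar a_k\varphi|^2}
$$
is bounded and harmonic, and it dominates $|e_{a_k}\circ\varphi|^2$. The Poisson formula gives
$$
u_k(z)\ge c\,\inf_{\zeta'\in J_k}\frac{1-|z|^2}{|\zeta'-z|^2}.
$$
Letting $k\to\infty$ yields (1.2) with $M=1/c$, a contradiction. ∎

**Lemma 5.2.** *Let $0\le K\in L^1(\mathbb T)$. There is a set of full measure such that every open arc $B$ with distinct endpoints in this set admits a function $g\in H^\infty$ satisfying:*

- *$\|g\|_\infty\le1$;*
- *$g$ has continuous, strictly positive boundary values on $B$;*
- *$|g|\le e^{-K}$ a.e. on $\mathbb T\setminus B$.*

*Proof.* By Fubini's theorem, $\int K(\zeta)|\zeta-\zeta_0|^{-1/2}dm(\zeta)<\infty$ for almost every $\zeta_0$. Let $B$ have two such endpoints $\zeta_1,\zeta_2$.

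Take a Möbius map of $\mathbb D$ onto the upper half-plane sending $B$ to $(0,\infty)$, and let $\gamma$ be its square root. Then $\gamma$ maps $\mathbb D$ onto the first quadrant, $B$ onto $(0,\infty)$, and the opposite open arc onto $\{iy:y>0\}$. On that arc, $dy/(1+y^2)$ is comparable to $|\zeta-\zeta_1|^{-1/2}|\zeta-\zeta_2|^{-1/2}dm$. Hence
$$
W(u)=\frac1\pi\int_0^\infty\Big(\frac1{u-iy}+\frac1{u+iy}\Big)K(\gamma^{-1}(iy))\,dy
$$
is analytic for $\operatorname{Re}u>0$ and real for $u>0$. Its real part is the Poisson integral of the even extension of $K(\gamma^{-1}(iy))$. Take $g=\exp(-W\circ\gamma)$. ∎

**Proposition 5.3.** *Let $\varphi,\psi$ be non-extreme symbols such that*
$$
\sup_a\int_J\Delta_a(\varphi,\psi)^2\,dm\to0\quad\text{as }m(J)\to0, \tag{5.1}
$$
*uniformly over arcs $J$. Then $\varphi$ and $\psi$ are joined by a $d$-continuous path of symbols that stays within distance $5d(\varphi,\psi)$ of $\varphi$.*

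*Proof.* Assume $\varphi\neq\psi$, and use the notation of Section 3. We join $\varphi$ to $\chi_1$ within distance $4d(\varphi,\psi)$ of $\varphi$. Interchanging $\varphi$ and $\psi$ leaves $\chi_1$ unchanged, so this suffices.

*Step 1: construction.* The function
$$
K=\log\frac{4(1+|p|)}{1-|\varphi|}
$$
is nonnegative and integrable on $\mathbb T$. Since $|p_a|\le2|p|/(1-|\varphi|)$,
$$
e^{-K}|p_a|\le\tfrac12\qquad(a\in\mathbb D). \tag{5.2}
$$

Identify $\mathbb T$ with $\mathbb R/\mathbb Z$. Choose a countable base $B_n=(x_n,y_n)$, $n\ge1$, for the topology of $(0,1)$, consisting of arcs to which Lemma 5.2 applies. Let $g_n$ be the corresponding functions, and define
$$
\omega_s=\sum_{n\ge1}2^{-n}(s-y_n)_+\,g_n\quad(0\le s\le1),\qquad
\omega_s=(2-s)\omega_1+(s-1)\quad(1\le s\le2).
$$
Then $\omega_0=0$, $\omega_2=1$, and $\|\omega_s-\omega_t\|_\infty\le2|s-t|$.

Let $\omega_s^+$ be the function on $\mathbb T$ obtained by replacing each $g_n$ by $g_n1_{B_n}$ in these formulas. It is nonnegative and lower semicontinuous. It is strictly positive on $(0,s^*)$, where $s^*=\min(s,1)$. Also $|\omega_s-\omega_s^+|\le e^{-K}$ a.e. By (3.2) and (5.2), almost everywhere and for all $a$,
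$$
|1+\omega_sp_a|\ge|1+\omega_s^+p_a|-\tfrac12\ge\tfrac12\max\big(1,\ \omega_s^+|p_a|\big). \tag{5.3}
$$

*Step 2: each $\chi_{\omega_s}$ is a symbol.* Let $0<\theta<1$. Since $\operatorname{Re}p>0$, we have $p^\theta\in H^1$. On $\mathbb T$,
$$
\operatorname{Re}(\omega_sp^\theta)\ge-e^{-K}|p|^\theta\ge-\tfrac14 .
$$
As $\omega_sp^\theta\in H^1$, its real part is at least $-\frac14$ in $\mathbb D$ as well. Letting $\theta\to1$ gives $\operatorname{Re}(1+\omega_sp)\ge\frac34$ in $\mathbb D$. Thus $\Phi_s=\chi_{\omega_s}$ is bounded and analytic.

By (3.3) and (5.3), $\inf_{a\in\mathbb D}|1-\bar a\Phi_s(\zeta)|>0$ for almost every $\zeta$. This forces $|\Phi_s(\zeta)|<1$. So $\Phi_s$ is a symbol, with $\Phi_0=\varphi$ and $\Phi_2=\chi_1$.

*Step 3: continuity.* By (3.4), $\Delta_a(\Phi_s,\Phi_t)=Q\,\Delta_a(\varphi,\psi)$, where (5.3) gives
$$
Q=\Big|\frac1{1+\omega_sp_a}-\frac1{1+\omega_tp_a}\Big|
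\le\min\left(4,\ \frac{4|\omega_s-\omega_t|\,|p_a|}{\max(1,\omega_t^+|p_a|)}\right).
$$
In particular $d(\varphi,\Phi_t)\le4d(\varphi,\psi)$.

Fix $t\in[0,2]$ and $\delta>0$. Let $E$ be the union of the open arcs of radius $\delta$ about $0$ and $t^*$, and suppose $|s-t|<\delta$.

- On the compact set $(0,t^*)\setminus E$ we have $\omega_t^+\ge c>0$, with $c$ independent of $s$ and $a$. There $Q\le8|s-t|/c$.
- A point $x\in(t^*,1)\setminus E$ satisfies $s,t<x<1$. So it lies in no $B_n$ whose coefficient in $\omega_s$ or $\omega_t$ is nonzero. At almost all such points $|\omega_s-\omega_t|\le|s-t|e^{-K}$, and (5.2) gives $Q\le2|s-t|$.

Consequently
$$
\limsup_{s\to t}d(\Phi_s,\Phi_t)^2\le16\sup_a\int_E\Delta_a(\varphi,\psi)^2dm .
$$
By (5.1), the right side tends to zero with $\delta$. ∎

**Proof of Theorem B.** All compact composition operators lie in the path component of $C_0$, for instance by Theorem A. So 2 implies 1.

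That 1 implies 3 follows from MacCluer's theorem and the fact that this component has more than one point.

Assume 3, and choose $\psi_k\ne\varphi$ with $d(\varphi,\psi_k)\to0$. Let $\varphi_k$ be the map $\chi_1$ built from the pair $(\varphi,\psi_k)$. By Proposition 3.1, $\varphi_k$ is non-extreme, has no finite angular derivative, and satisfies $d(\varphi,\varphi_k)\le d(\varphi,\psi_k)$. This proves 4.

Assume 4, with approximating symbols $\varphi_k$ for $k\ge1$, and put $\varphi_0=0$. By Lemma 5.1, each pair $(\varphi_k,\varphi_{k+1})$ satisfies (5.1). Proposition 5.3 joins this pair by a path within distance $5d(\varphi_k,\varphi_{k+1})$ of $\varphi_k$. Traverse the $k$th path during the time interval $[1-2^{-k},1-2^{-k-1}]$. These paths shrink to $\varphi$, so their concatenation extends continuously to time $1$ with value $\varphi$. This proves 2. ∎

**Remark.** Theorems A and B hold on every $H^p$, $0<p<\infty$. Compactness of linear combinations of composition operators is independent of $p$ [8]; see [13] for differences with $p\ge1$. The topology is also independent of $p$. Indeed, if $C_{\varphi_k}\to C_\varphi$ on one $H^p$, then $\varphi_k(0)\to\varphi(0)$. The differences are then uniformly bounded on each $H^q$, and real interpolation of Hardy spaces gives convergence for every finite $q$.

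## 6. Bergman spaces and Lipschitz symbols

**Proof of Theorem D.** Clearly 2 implies 1.

*Necessity of (1.1).* We apply MacCluer's method [11] to rescaled limits of the symbols. Work on the space with kernels $K_z(x)=(1-\bar zx)^{-\beta}$, $\beta\ge1$. This is $H^2$ for $\beta=1$ and $A_\alpha^2$ for $\beta=\alpha+2$.

The squared distance from $K_x$ to the line $\mathbb CK_y$ is
$$
\|K_x\|^2\big(1-(1-\rho(x,y)^2)^\beta\big)\ge\|K_x\|^2\rho(x,y)^2 .
$$
Since $C_\chi^*K_z=K_{\chi(z)}$, any two symbols $\chi,\nu$ satisfy
$$
\|C_\chi-C_\nu\|^2\ge w_\chi(z)^\beta\,\rho(\chi(z),\nu(z))^2\qquad(z\in\mathbb D). \tag{6.1}
$$

Suppose (1.1) fails. After passing to a subsequence and interchanging the symbols if necessary, we have
$$
\rho(\varphi(z_k),\psi(z_k))\to1,\qquad w_\varphi(z_k)\ge\delta>0 .
$$
Then $|z_k|\to1$ and $|\varphi(z_k)|\to1$. Put
$$
\zeta_k=\frac{z_k}{|z_k|},\quad\eta_k=\frac{\varphi(z_k)}{|\varphi(z_k)|},\quad
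\varepsilon_k=\frac{1-|z_k|}{1+|z_k|},\quad M_k(u)=\frac{1-\varepsilon_ku}{1+\varepsilon_ku}.
$$
The map $M_k$ sends the right half-plane $\Pi$ onto $\mathbb D$, and $\zeta_kM_k(1)=z_k$.

Fix a free ultrafilter $\mathcal U$ on the positive integers. For every symbol $\chi$ define
$$
\widehat\chi(u)=\lim_{\mathcal U}M_k^{-1}\big(\bar\eta_k\,\chi(\zeta_kM_k(u))\big).
$$
By Montel's theorem, $\widehat\chi$ is either an analytic self-map of $\Pi$ or a constant in $\partial\Pi\cup\{\infty\}$. In the first case, the identity $1-|M_k(u)|^2=4\varepsilon_k\operatorname{Re}u/|1+\varepsilon_ku|^2$ gives
$$
\lim_{\mathcal U}w_\chi(\zeta_kM_k(u))=\frac{\operatorname{Re}u}{\operatorname{Re}\widehat\chi(u)}. \tag{6.2}
$$

For a self-map $F$ of $\Pi$, let $c(F)=\inf_u\operatorname{Re}F(u)/\operatorname{Re}u$. By the half-plane Julia–Carathéodory theorem, $F(u)/u\to c(F)$ as $u\to\infty$ along every ray from $0$ in $\Pi$.

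The function $w_\varphi$ is bounded, by the Schwarz lemma. Thus $\widehat\varphi(1)=\lim_{\mathcal U}1/w_\varphi(z_k)$ is finite and positive. So $\widehat\varphi$ is a self-map of $\Pi$, and (6.2) shows that $c=c(\widehat\varphi)$ is positive. Define
$$
\mathcal Y=\{\chi:\ \widehat\chi\text{ is a self-map of }\Pi\text{ and }c(\widehat\chi)=c\}.
$$
Then $\varphi\in\mathcal Y$. On the other hand, $\rho(\varphi(z_k),\psi(z_k))\to1$ forces $\widehat\psi(1)\notin\Pi$, so $\psi\notin\mathcal Y$.

Let $\chi\in\mathcal Y$ and $\nu\notin\mathcal Y$. By (6.1) and (6.2),
$$
\|C_\chi-C_\nu\|^2\ge\Big(\frac{\operatorname{Re}u}{\operatorname{Re}\widehat\chi(u)}\Big)^\beta q(u)^2,\qquad
q=\left|\frac{\widehat\chi-\widehat\nu}{\widehat\chi+\overline{\widehat\nu}}\right|,
$$
where $q=1$ if $\widehat\nu$ is a boundary constant. Let $u\to\infty$ along the ray $\arg u=\theta$. The first factor tends to $c^{-\beta}$. If $\widehat\nu$ is a self-map, then $c'=c(\widehat\nu)\neq c$, and
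$$
q(u)\to\frac{|c-c'|}{|ce^{i\theta}+c'e^{-i\theta}|}.
$$
This tends to $1$ as $\theta\to\pi/2$. In either case $\|C_\chi-C_\nu\|^2\ge c^{-\beta}$.

Thus $\mathcal Y$ defines an open and closed set of operators containing $C_\varphi$ but not $C_\psi$. This proves that 1 implies 3, together with the assertion about $H^2$.

*3 implies 2.* Write $\varphi_t=(1-t)\varphi+t\psi$ and $dA_\gamma=(1-|z|^2)^\gamma dA$. For $\gamma>-1$, $\kappa\ge0$ and analytic $F$,
$$
\int|F\circ\varphi_t|^2(1-|\varphi_t|^2)^\kappa\,dA_\gamma\le C\int|F|^2\,dA_{\gamma+\kappa}, \tag{6.3}
$$
uniformly in $t$. Indeed, the operators $C_{\varphi_t}$ are uniformly bounded on $A^2_\gamma$. So $A_\gamma\circ\varphi_t^{-1}$ gives mass $O(h^{\gamma+2})$ to Carleson boxes of size $h$. The extra weight improves this to $O(h^{\gamma+\kappa+2})$, and the Carleson embedding theorem gives (6.3).

Given $\varepsilon>0$, use (1.1) to choose $r<1$ such that $w_\varphi,w_\psi\le\varepsilon$ on $E=\{z:\rho(\varphi(z),\psi(z))>r\}$. Then $w_{\varphi_t}\le\varepsilon$ on $E$ too. With $\kappa=(\alpha+1)/2$ and $\gamma=\alpha-\kappa$, inequality (6.3) gives
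$$
\int_E|f\circ\varphi_t|^2dA_\alpha\le C\varepsilon^\kappa\|f\|^2_{A^2_\alpha}.
$$
Off $E$ we have $|\varphi-\psi|\le C_r(1-|\varphi_t|^2)$, because pseudohyperbolic discs are convex. Applying (6.3) to $f'$ with weight exponent $2$ gives
$$
\int_{\mathbb D\setminus E}|\partial_t(f\circ\varphi_t)|^2dA_\alpha\le C_r'\int|f'|^2dA_{\alpha+2}\le C_r''\|f\|^2_{A^2_\alpha}.
$$
Hence $\|C_{\varphi_s}-C_{\varphi_t}\|\le C\varepsilon^{\kappa/2}+C(\varepsilon)|s-t|$, which proves continuity. ∎

**Corollary 6.1.** *Let $\varphi,\psi$ be symbols with bounded derivatives.*

*(a) $C_\varphi$ and $C_\psi$ lie in the same component of $\mathcal C(H^2)$ if and only if $\sup_{z\in\mathbb D}\rho(\varphi(z),\psi(z))<1$.*

*(b) $C_\varphi$ is isolated in $\mathcal C(H^2)$ if and only if $\varphi$ is extreme.*

*Proof.* Let $L\ge1$ bound both derivatives.

(a) Sufficiency is essentially [10, Proposition 6.1]. With $\varphi_t$ as above, the hypothesis gives $|\varphi-\psi|\le C(1-|\varphi_t|)$ on $\overline{\mathbb D}$. Thus $|\partial_te_a(\varphi_t)|\le C|k_a(\varphi_t)|$. The $C_{\varphi_t}$ are uniformly bounded, so the segment is Lipschitz for $d$.

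For necessity, take $z\in\mathbb D$. By symmetry, assume $h=1-|\varphi(z)|\le1-|\psi(z)|$. Put $z'=(1-\frac h{2L})z$. Both symbols change by at most $h/2$ from $z$ to $z'$, so
$$
\rho(\varphi(z),\varphi(z'))\le\tfrac12,\qquad\rho(\psi(z),\psi(z'))\le\tfrac12,\qquad w_\varphi(z')\ge\frac1{6L}.
$$
By (1.1), $\rho(\varphi(z'),\psi(z'))$ is bounded away from $1$, uniformly in $z$. The triangle inequality for the hyperbolic metric finishes the proof.

(b) Isolation implies extremality by [14]. Conversely, let $\varphi$ be extreme, and put
$$
E_a=\{\zeta\in\mathbb T:|\varphi(\zeta)-a|<2(1-|a|)\},\qquad\Omega=\{a:E_a\ne\emptyset\}.
$$
If $|x-a|<3(1-|a|)$, then $|k_a(x)|^2\ge1/(25(1-|a|))$. This has two consequences. First, $m(E_a)\le25\|C_\varphi\|^2(1-|a|)$. Second, for $a\in\Omega$ the inequality $|\varphi-a|<3(1-|a|)$ holds on an arc of measure $(1-|a|)/(\pi L)$, so $\tau_\varphi(a)\ge1/(25\pi L)$.

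If $r\le|\varphi(\zeta)|$ and $|\theta-\arg\varphi(\zeta)|<1-r$, then $\zeta\in E_{re^{i\theta}}$. Therefore
$$
25\|C_\varphi\|^2\lambda(\Omega)\ge\int_{\mathbb D}\frac{m(E_a)}{1-|a|}\,d\lambda(a)
\ge\frac1\pi\int_{\mathbb T}\int_0^{|\varphi|}\frac{r\,dr}{1-r}\,dm=\infty .
$$
By Theorem C, $C_\varphi$ is isolated. ∎
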